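\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\dist}{dist}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\OO{\mathcal O}
\def\NN{\mathcal N}
\def\Nm{\mathrm N}
\def\pp{\mathfrak p}
\def\qq{\mathfrak q}
\def\nn{\mathfrak n}
\def\fa{\mathfrak a}
\def\mm{\mathsf m}
\def\dd{\mathrm d}
\def\ol{\overline}

\begin{document}

\title{On the regulator for $K_4$ of certain curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Beilinson's regulator on $K_4^{(3)}$ is surjective for the curves
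$s(y)=A(x)y^m+B(x)$, with $s$, $A$ and $B$ rational functions, over any number
field $k$. So such a curve of genus $g$ has the $g[k:\Q]$ independent elements
that Beilinson's conjecture predicts. By Hermite's normal form of the quintic,
this applies to every curve of gonality at most five, hence to every curve of
genus at most eight. It also applies to the non-hyperelliptic curves of all
composite genera for which Liu and de Jeu studied $K_2$.
\end{abstract}

\maketitle

\section{Introduction}

Borel proved that the regulator maps $K_{2n-1}$ of a number field $k$ onto a
lattice, with covolume given by $\zeta_k(n)$ \cite{Bo}. After Bloch had found an
analogue for some elliptic curves \cite{Bl}, Beilinson conjectured one for all
smooth projective varieties \cite{Be85}. For a curve $C$ of genus $g$ over $k$
and $n\ge2$, the conjecture asserts first of all that $K_{2n-2}^{(n)}(C)$ has
$g[k:\Q]$ elements with independent regulators.

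We recall what this means for $n=3$. For a field $F$ of characteristic $0$, write
$F_\Q^*=F^*\otimes\Q$. Let $B_2(F)$ be the $\Q$-vector space on symbols
$\{f\}_2$, with $f$ in $\mathbb P^1(F)$, modulo $\{0\}_2$, $\{1\}_2$,
$\{\infty\}_2$ and the five-term relations. Following Goncharov \cite{Go}, put
\[
\delta\{f\}_2=(1-f)\wedge f,\qquad \delta(\{f\}_2\otimes h)=(1-f)\wedge f\wedge h .
\]
Now let $F=k(C)$, with $C$ smooth, projective and geometrically irreducible. An
element $\Xi$ of $B_2(F)\otimes F_\Q^*$ is a \emph{cocycle} if $\delta\Xi=0$. Its
residue at a point $P$ is defined by
$\partial_P(\{f\}_2\otimes h)=\ord_P(h)\{f(P)\}_2$, and lies in the kernel of
$\delta$ on $B_2(k(P))$. We call $\Xi$ \emph{unramified} if all its residues
vanish. With $D$ the Bloch--Wigner dilogarithm, let
\[
\rho(\{f\}_2\otimes h)=D(f)\,\dd\arg h
-\tfrac13\log|h|\bigl(\log|1-f|\,\dd\log|f|-\log|f|\,\dd\log|1-f|\bigr).
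\]
For an unramified cocycle, $\rho(\Xi)$ defines a class in
$H^1(C\times_\Q\C,\R)^+$. Up to a twist, this space of dimension $g[k:\Q]$ is the
target of Beilinson's regulator on $K_4^{(3)}(C)\subseteq K_4(C)\otimes\Q$. We
call the regulator \emph{surjective} if its image spans this space. We need two
known results.
\begin{enumerate}
\item[(I)] Up to a fixed non-zero factor, the class of $\rho(\Xi)$ for an
unramified cocycle $\Xi$ is the regulator of an element of $K_4^{(3)}(C)$
(de Jeu \cite[Section~5]{dJ}, building on \cite{Go}).
\item[(II)] For a number field $k'$, the values of $D$ at all embeddings give an
injective map on $\ker(\delta|_{B_2(k')})\otimes\R$ (Borel \cite{Bo}, Suslin
\cite{Su}).
\end{enumerate}

Elements with non-zero regulators are hard to find. They are known in all weights
for modular curves \cite{Be86} and for certain CM elliptic curves \cite{De89}.
Explicit cocycles as above have been given on modular curves \cite{Br} and on
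Fermat curves \cite{BLN}. For $n=2$, Dokchitser, de Jeu and Zagier \cite{DJZ} and
Liu and de Jeu \cite{LdJ} constructed $g$ elements on families of curves of
arbitrary genus, and in \cite{LdJ} these are proved independent by letting the
curve degenerate. This gives the predicted number over $\Q$, but not over a
general number field. For $n=3$ that method is unavailable, because the
regulators are locally constant in families.

Our aim is to prove surjectivity for $n=3$, over every number field, for the
curves with an equation
\[
s(y)=A(x)y^m+B(x).
\]
The precise statement is Theorem~\ref{thm:main}. By Corollary~\ref{cor:main},
\emph{the regulator on $K_4^{(3)}$ is surjective for every curve of gonality at
most five over a number field, and in particular for every curve of genus at most
eight}. We do not reach all curves. Nor do we prove that the regulator is
injective, or relate it to the value of $L(H^1(C),\cdot)$ at $3$.

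Like the elements of \cite{LdJ}, ours come from linear relations among three
functions. The equation gives a family of these, with coefficients in $k(x)$. We
turn it into elements $\xi_e$, indexed by triples $e=(a,c,G)$, that resemble the
Massey products of \cite{De95}. They fail to be cocycles because of terms
involving certain algebraic numbers, and we cancel those terms by using triples
for which the numbers have only small prime factors. Zagier used small primes in
this way for polylogarithms of numbers \cite{Za}. The difficulty is to keep the
regulator from cancelling too. For this we use a positivity argument in the spirit
of Garland \cite{Ga}, together with techniques from additive combinatorics
\cite{GT,CFZ} and a pruning procedure like the one used for expanders in
\cite{Up}.

We define the $\xi_e$ in Section~\ref{sec:construction}, and list curves to which
the construction applies in Section~\ref{sec:which}. In Section~\ref{sec:periods}
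we show, by a monodromy calculation, that the conditions at the infinite places do
not force the periods to vanish. Section~\ref{sec:primes} describes the
distribution of the triples with small prime factors. The two are combined in
Section~\ref{sec:main}.

\section{Construction of cocycles for certain curves}\label{sec:construction}

Suppose that the function field of $C$ is generated by non-constant functions $x$
and $y$ with
\begin{equation}\label{eqn:curve}
s(y)=A(x)y^m+B(x).
\end{equation}
Here $m\ge1$ and $s,A,B$ are rational functions. We always require that $A\ne0$,
that $s$ is not constant, and that $s(\zeta y)\ne s(y)$ for every $m$-th root of
unity $\zeta\ne1$. Then $k(y)=k(y^m,s(y))$, so $x$ and $s(y)$ generate the
function field. We assume that $k$ contains the $m$-th roots of unity
$\zeta_1,\dots,\zeta_m$. Write
\[
\sigma(x,c)=A(x)c^m+B(x)=P(x,c)/Q(x),\qquad s=S_1/S_2
\]
in lowest terms.

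A \emph{triple} $e=(a,c,G)$ consists of two constants and a polynomial $G$ of
degree $d=2m+3$, which we also view as a binary form. Triples are taken outside a
suitable proper Zariski closed set. A \emph{line} in direction $1$, $2$ or $3$ is
a set of triples in which only $a$, $c$ or $G$ varies, respectively. Put
\[
N_0(e)=G(P(a,c),Q(a)),\qquad N_j(e)=G(S_1(\zeta_jc),S_2(\zeta_jc))\quad(1\le j\le m).
\]

For a root $\beta$ of $G$, let
\[
t=x-a,\quad u=y^m-c^m,\quad v=s(y)-\beta,\quad w=\sigma(x,c)-\beta,\quad h=v/(Au).
\]
The numerators of $v$ and $w$ are $v^*=S_1-\beta S_2$ and $w^*=P-\beta Q$.
Equation \eqref{eqn:curve} says that $v-w=Au$, so
\begin{equation}\label{eqn:steinberg}
\delta\{v/w\}_2=h\wedge w+u\wedge v+A\wedge v .
\end{equation}
For a rational function $f$ of $z$ with numerator $f^*$, and a constant $z_0$, let
$[f;z_0]=\sum_\theta\{(z-\theta)/(z-z_0)\}_2$, where $\theta$ runs through the
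roots of $f^*$. Then
\begin{equation}\label{eqn:line}
\delta[f;z_0]=\frac{f^*}{f^*(z_0)}\wedge(z-z_0)+\sum_\theta(z_0-\theta)\wedge(z-\theta).
\end{equation}
We view $w$ as a function of $x$ and $v$ as a function of $y$, and define
\[
\xi_e=\sum_\beta\Bigl(\{v/w\}_2\otimes t-[w;a]\otimes h+\sum_{j=1}^m[v;\zeta_jc]\otimes t\Bigr).
\]
By \eqref{eqn:steinberg} and \eqref{eqn:line},
\begin{equation}\label{eqn:top}
(\delta\otimes\mathrm{id})\xi_e\equiv\sum_\beta\bigl((h\wedge w)\otimes t-(w\wedge t)\otimes h\bigr)
\end{equation}
modulo tensors that have a constant entry or do not depend on one of $a,c,G$.

\begin{proposition}\label{prop:cocycle}
Let $n$ be a finitely supported $\Q$-valued function on the triples over $k$.
Suppose that the following sums vanish, the last two in $\ol k{}^*_\Q$:
\begin{enumerate}
\item[(i)] $\sum n(e)$ on every line;
\item[(ii)] $\sum N_j(e)\otimes n(e)$ on every line in direction $3$, for all $j$;
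\item[(iii)] $\sum(z-\theta)\otimes n(e)$ on every line in direction $1$ or $2$,
where $z$ is the varying coordinate and $\theta$ is any root of any $N_j$, viewed
as a polynomial in $z$.
\end{enumerate}
Then $\sum n(e)\xi_e$ is a cocycle.
\end{proposition}

\begin{proof}
By (i) we may omit terms that do not depend on one of $a,c,G$. Let $\theta$ and
$\theta'$ run through the roots of $w^*$ and $v^*$. What remains of
$\delta\xi_e$ is the sum over $\beta$ of
\begin{multline*}
w^*(a)\wedge t\wedge v-\sum_\theta(a-\theta)\wedge(x-\theta)\wedge h
+\sum_{j,\theta'}(\zeta_jc-\theta')\wedge(y-\theta')\wedge t\\
-w^*(a)\wedge t\wedge Au-\sum_jv^*(\zeta_jc)\wedge(y-\zeta_jc)\wedge t .
\end{multline*}
The first three terms cancel by (i) and (iii), in directions $2$, $1$ and $2$. Let
$G_d$ be the leading coefficient of $G$. Summing the last two terms over $\beta$
replaces their first entries by $N_0/G_d$ and $N_j/G_d$. By (ii), only
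$G_d\wedge t\wedge Au+G_d\wedge u\wedge t=G_d\wedge t\wedge A$ is left, and this
does not depend on $c$.
\end{proof}

\section{Which curves have such an equation?}\label{sec:which}

In this section the base field is $\ol\Q$.

\begin{proposition}\label{prop:which}
A curve of positive genus has an equation \eqref{eqn:curve} in each of the
following cases.
\begin{enumerate}
\item[(1)] Its gonality is at most $5$. This holds if its genus is at most $8$.
\item[(2)] It is defined by $f_1(x)f_2(y)=1$ or by $f_1(x)f_2(y)(y-x+\gamma)=1$,
with $f_1$ and $f_2$ non-constant polynomials and $\gamma$ a constant.
\end{enumerate}
\end{proposition}

The curves in (2) include those of \cite[Section~5]{LdJ} with $N_3\le1$, among
which are non-hyperelliptic curves of every composite genus.

\begin{proof}
The gonality is at most $(g+3)/2$. Let $x$ be a function of degree $n\le5$. If
$n=5$, then by Hermite's theorem \cite[Main Theorem]{Kr} the function field has a
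generator $y$ over $\ol\Q(x)$ with
\[
y^n+f_1(x)y^{n-2}+f_2(x)(y+1)=0,\qquad f_2\ne0 .
\]
The same holds if $n=4$, as one sees by rescaling a general element of trace $0$.
So $(y+1)/y^{n-2}=-(y^2+f_1)/f_2$, which is \eqref{eqn:curve} with $m=2$. If
$n\le3$, there is a generator with $y^n=A(x)y+B(x)$ and $A\ne0$. In (2), write
$y/f_2(y)=f_1(x)y$ or $1/f_2(y)=f_1(x)y+(\gamma-x)f_1(x)$.
\end{proof}

\section{Periods of the elements}\label{sec:periods}

From now on $k$ is totally imaginary, and $\iota$ runs through its complex
embeddings up to conjugation. We consider triples with coefficients in
$k\otimes\R=\prod_\iota\C$.

Fix a non-zero $\gamma=(\gamma_\iota)$ in $\bigoplus_\iota H_1(C_\iota,\R)$.
Choose $\iota_0$ with $\gamma_{\iota_0}\ne0$, and a general point $P_0$ of
$C_{\iota_0}$. Represent $\gamma$ by a real combination of general loops. Let $U$
be a neighbourhood of $(x(P_0),y(P_0),s(y(P_0)))$ so small that, for
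$(a,c,\beta)$ in $U$, the zeroes and poles of $t,u,v,w$ stay in small discs that
the loops avoid. Let $\Omega=\Omega_1\times\Omega_2\times\Omega_3$ be a small
polydisc around a general triple for which $(a,c,\beta)$ is in $U$ at $\iota_0$,
for one root $\beta$ of $G$.

We attach to each direction $i$ a vector $\ell_i$ of real analytic functions on
$\Omega$. With $\theta$ as in Proposition~\ref{prop:cocycle}(iii), its entries are
\begin{align*}
\ell_1&:\ 1\text{ and the }\log|a-\theta|_\iota;\\
\ell_2&:\ 1,\text{ the }\log|c-\theta|_\iota\text{ and the }D(\partial_P\xi_e);\\
\ell_3&:\ 1,\text{ the }\log|N_j|_\iota\text{ and the }D(\partial_P\xi_e).
\end{align*}
Here $P$ runs through the zeroes and poles of $t$ and the $h$ on the $C_\iota$,
viewed as analytic functions of $e$. Each $P$ depends on at most one of $a,c,G$.
Keeping the entry $1$, we omit entries until the remaining ones form a basis of
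their span on a general line in direction $i$. After shrinking $\Omega$ they do so
on every such line. Let $J$ bound the lengths of the $\ell_i$.

A \emph{grid} is a finite product $X=X_1\times X_2\times X_3$ in $\Omega$, with
repeated points allowed. It is a $K$-grid if all $|X_i|=K$. Let
$z=(z_1,z_2,z_3)$, where $z_i$ assigns a real vector to each line of $X$ in
direction $i$. We define a function on $X$ by
\[
(T_Xz)(e)=\sum_{i=1}^3z_i(\text{the line through }e\text{ in direction }i)\cdot\ell_i(e).
\]
We call a grid general if it lies outside a suitable proper real analytic subset.

Call a holomorphic germ \emph{elementary} if it is a polynomial in logarithms and
dilogarithms of algebraic functions of $e$, and in iterated integrals of length at
most $2$, along our loops, of the forms $\dd\log f$ with $f$ occurring in
$\delta\xi_e$. We integrate a tensor of functions by taking the iterated integral
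of their $\dd\log$, with $f\wedge f'=f\otimes f'-f'\otimes f$.

\begin{lemma}\label{lemma:period}
There is a function $R$ on $\Omega$ with
$\int_\gamma\rho(\sum n(e)\xi_e)=\sum n(e)R(e)$ for every cocycle
$\sum n(e)\xi_e$. It is the sum of
$\frac13\re\int_\gamma(\delta\otimes\mathrm{id})\xi_e$ and a polynomial in
elementary germs and their conjugates.
\end{lemma}

\begin{proof}
Along a loop with base point $O$, normalise all logarithms to be real at $O$. This
is compatible with products. Let $L_i=p_i+\sqrt{-1}\,q_i$, for $i=1,2,3$, be the
logarithms of $1-f$, $f$ and $h$, and put
\[
\Lambda=\sqrt{-1}\,D(f(O))+\tfrac12\int_O(L_2\,\dd L_1-L_1\,\dd L_2).
\]
Then $D(f)=\im\Lambda+\frac12(q_1p_2-p_1q_2)$, and expanding gives
\begin{multline*}
\rho(\{f\}_2\otimes h)=-\tfrac23\re(\Lambda\,\dd L_3)
-\tfrac13\sum_{\pi\in\mathfrak S_3}\operatorname{sgn}(\pi)\,p_{\pi(1)}q_{\pi(2)}\,\dd q_{\pi(3)}\\
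+\dd\bigl(p_3\re\Lambda-\tfrac13\re(L_3\Lambda)+\tfrac16q_3(q_1p_2-p_1q_2)\bigr).
\end{multline*}
The alternating sum cancels in a cocycle. We define $R$ by integrating the other
two terms.
\end{proof}

\begin{proposition}\label{prop:monodromy}
If $K>3J$ and $X$ is a general $K$-grid, then $R|_X$ is not in the image of $T_X$.
\end{proposition}

\begin{proof}
Because $K^3>3JK^2$, Cramer's rule gives a function $n$ on $X$ that is orthogonal
to the image of $T_X$, is non-zero for general $X$, and has values that are
polynomials in the entries of the $\ell_i(e)$. Suppose that $\sum n(e)R(e)$
vanishes identically in $X$. We shall show that $n(e_0)=0$ for any $e_0=(a,c,G)$
in $X$, which is a contradiction.

The sums of $n$ on lines vanish, so we may replace
$(\delta\otimes\mathrm{id})\xi_e$ in $R$ by the right-hand side $S_e$ of
\eqref{eqn:top}. We obtain a polynomial identity in holomorphic germs and their
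conjugates. It remains valid if we fix the conjugate variables and continue the
holomorphic ones analytically.

We use three closed paths at $\iota_0$. Along $\lambda_\beta$, the root $\beta$
turns once around $s(y(P_1))$, where $P_1$ is the point near $P_0$ with $x=a$.
Along $\lambda_c$, the coordinate $c$ turns once around the solution of
$\sigma(a,c)=\beta$ near $y(P_0)$. Each is a tiny circle joined to the starting
point by a general path in $U$. Let $\lambda$ be their commutator. For
$\lambda_a$, choose a loop on $C_{\iota_0}$ that has non-zero intersection number
with $\gamma_{\iota_0}$. Let $a$ travel to its image under $x$, follow that image
until all points with $x=a$ have returned to their places, and travel back. We
keep those points outside the small discs while $a$ follows the image.

The path $\lambda$ fixes logarithms and integrals along our loops, and adds
constants to dilogarithms. The path $\lambda_a$ changes the generators of the
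elementary germs by linear combinations of logarithms and constants. So
$\lambda_a\lambda$ and $\lambda\lambda_a$ have the same effect on elementary
germs.

Now consider $\int_\gamma S_e$. It is fixed by $\lambda_a$ unless $a$ is a
coordinate of $e$. In that case it changes by a residue each time a zero $P$ of $t$
crosses a loop. Written as words, the terms of $S_e$ are $hwt-wht-wtg'+twh$ with
$g'=h$. Put $I(P)=\int_O^Ph\otimes w$. Modulo germs fixed by $\lambda$, their
residues are $I(P)$, $I(P)$, $0$ and $I(P)$. So $\lambda_a$ adds
\[
\pm6\pi\sqrt{-1}\sum_\beta\sum_Pi_P\,I(P)
\]
modulo such germs, where $i_P$ is the intersection number of the path of $P$ with
$\gamma_{\iota_0}$. By construction $i_{P_1}\ne0$.

The commutator $\lambda$ fixes $I(P)$ unless it involves both our $c$ and our
$\beta$. By \eqref{eqn:steinberg} and \eqref{eqn:line}, $I(P)$ is
$\pm\Li_2((v/w)(P))$ plus dilogarithms of the arguments in the $[v;\zeta_jc]$,
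again modulo germs fixed by $\lambda$. The path $\lambda$ adds to $\Li_2(f)$ the
constant $\pm4\pi^2$ times the determinant of the winding numbers of $f$ and $1-f$
along $\lambda_\beta$ and $\lambda_c$. For the arguments in $[v;\zeta_jc]$, the
winding numbers along $\lambda_c$ vanish. For $(v/w)(P)$ with $P\ne P_1$, those
along $\lambda_\beta$ vanish, because $s(y)$ separates the points with $x=a$. For
$(v/w)(P_1)$ they are $(1,0)$ and $(-1,-1)$.

So the two continuations of our identity differ by a non-zero constant times the
continuation of $n(e_0)$. Hence $n(e_0)=0$.
\end{proof}

We need a version of this for large grids, with uniform constants. Norms on a grid
and on its sets of lines are $L^2$-norms for the uniform probability measures.

\begin{proposition}\label{prop:closed}
There are $K\ge4$, $\varepsilon_0>0$, and unions $\Omega_i'\subset\Omega_i$ of $K$
disjoint congruent cubes, with the following properties. Let $V$ be a grid such
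that $V_i\subset\Omega_i'$ has at least a proportion $1/(2K)$ of its points in
each cube.
\begin{enumerate}
\item[(1)] For all $z$ we have
$\|R-T_Vz\|^2\ge\varepsilon_0\bigl(1+\dist(z,\ker T_V)^2\bigr)$.
\item[(2)] On every line in direction $i$, the Gram matrix of $\ell_i$ is at least
$\varepsilon_0$.
\item[(3)] Let $c,c'$ lie in different cubes, and likewise $G,G'$. On each of the
four lines in direction $1$ that they determine, take a combination $f_l$ of the
entries of $\ell_1$ with mean $0$. Then
$\|\sum f_l\|^2\ge\varepsilon_0\sum\|f_l\|^2$ in $L^2(V_1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X$ be a general $K$-grid with $K\ge4J$. We take very small cubes around the
points of the $X_i$. Then (2) is clear. So is (3), because the roots $\theta$ on
the four lines are all distinct, so that $1$ and the $\log|a-\theta|_\iota$ are
linearly independent.

For (1), write $\mathcal K(X)=\ker T_X$, and let $k(K)$ be its dimension. For a
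new point $v_i$ of $\Omega_i$, let $d_i(K)$ be the general dimension of the kernel
of the restriction $\mathcal K(X+v_i)\to\mathcal K(X)$. Since $\ell_i$ is
independent on lines, an element of this kernel is determined by its restriction
to $X'+v_i$, for any $J$-subgrid $X'$ of $X$. So $d_i(K)$ is non-increasing, and
$\sum_id_i(K)$ equals a constant $d'$ for large $K$. Using the points of $X$
outside $X'$ as the $v_i$ gives $k(K)\ge(K-J)d'$.

For the same reason, $\mathcal K(X+v_1+v_2+v_3)$ injects into the fibre product of
the $\mathcal K(X+v_i)$ over $\mathcal K(X)$. Hence $k(K+1)\le k(K)+d'$. The
integers $k(K)-Kd'$ are therefore eventually constant, and we fix $K$ so large
that $k(K+1)=k(K)+d'$. Then the injection is bijective, and the maps
$\mathcal K(X+v_i)\to\mathcal K(X)$ are surjective. This persists for all $X$ with
one point in each cube and all $v_i$ in $\Omega_i'$. Indeed, $k(K)$ and the $d_i$
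keep their general values there, while the dimension of
$\mathcal K(X+v_1+v_2+v_3)$ can only go up. The matrices involved have constant
rank, so the linear systems below have solutions with uniform bounds.

Given $z$ on $V$, choose such an $X$ in $V$ at random. Replace $z|_X$ by the
nearest element of $\mathcal K(X)$. For each $v$ in each $V_i$, extend it to the
element of $\mathcal K(X+v)$ nearest to $z$. By what we have shown, these
extensions determine an element $z'$ of $\mathcal K(V)$. On the line given by $v$
and $v'$, the difference $z-z'$ is bounded by a constant times the values of
$T_Vz$ on $X+v+v'$. Averaging over $X$ gives $\dist(z,\ker T_V)\ll\|T_Vz\|$.
Averaging Proposition~\ref{prop:monodromy} over $X$ gives $\|R-T_Vz\|\gg1$.
Together these imply (1).
\end{proof}

\section{Triples with only small prime factors}\label{sec:primes}

Subdivide the cubes of Proposition~\ref{prop:closed} into smaller congruent cubes,
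called \emph{cells}. We use a large integer $r$, and large parameters $w_0$, $L$
and $Z$. In this section, $o(1)$ is a quantity that becomes arbitrarily small if,
with $r$ and the cells fixed, we take first $w_0$ and $L$ and then $Z$ large
enough. The letter $\vartheta$ denotes small positive constants.

Let $p_j,q_j$ be coprime forms in three variables over $\OO_k$ that homogenise
$\sigma(a,c)$ for $j=0$, and $s(\zeta_jc)$ for $j\ge1$. Fix an integral triple
$(a_0,c_0,G_0)$ for which all $N_j^0=G_0(p_j(a_0,c_0,1),q_j(a_0,c_0,1))$ are
non-zero. Let $W$ be the product of the primes up to $w_0$, and put
$M=W\prod_j|\Nm N_j^0|$. Let $b\equiv1\bmod M$ be a random prime in $[Z,2Z]$, and
let $H$ be a large integral power of the integer $Z$. Our grid $V$ consists of the
triples
\[
e=(a_1/b,\,c_1/b,\,G_1/H)\in\Omega_1'\times\Omega_2'\times\Omega_3'
\]
with $(a_1,c_1,G_1)$ integral and congruent to $(a_0,c_0,G_0)$ modulo $M$. We
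evaluate $p_j,q_j$ at $(a_1,c_1,b)$. Then $G_1(p_j,q_j)$ is $N_j(e)$ times a
factor independent of $e$, and
\[
\nn_j(e)=\bigl(G_1(p_j,q_j)/N_j^0\bigr)
\]
is an integral ideal prime to $W$. Choose $Y_j$ with
$\log\Nm\nn_j=r\log Y_j+O(1)$. The exponent of $H$ will depend only on the
equation and on $k$, and we take $r$ so large that $Y_j<Z^{1/100}$.

Fix a smooth even probability density $\varphi$, positive exactly on $(-1,1)$, and
let $\varphi_n$ be its $n$-fold convolution. A \emph{label} $\pi$ of type $j$
consists of a prime ideal $\pp$ for which
\[
\tau(\pi)=(\log\Nm\pp-\log Y_j)/L
\]
is in $(-1,1)$, a class of $c$ modulo $\pp$, and, if $j=0$, a class of $a$ modulo
$\pp$. We exclude the classes on which $p_j$ and $q_j$ both vanish. A random label
has $\pp$ distributed as $\varphi(\tau)/(\Lambda_j\Nm\pp)$, with $\Lambda_j$ the
normalising constant, and has uniform classes.

Let $\psi(a,\pi)$ and $\psi(c,\pi)$ be $\Nm\pp$ times the indicator functions of
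these classes, with $\psi(a,\pi)=1$ if $j\ge1$. Let $\psi(G,\pi)$ be $\Nm\pp$
times the indicator function of $G_1(p_j,q_j)\equiv0\bmod\pp$, evaluated on these
classes. For a set of coordinates, $\psi$ denotes the product.

Let $\Sigma$ be the set of the $e$ in $V$ together with ordered factorisations
$\nn_j(e)=\pp_{j,1}\cdots\pp_{j,r}$ for all $j$, into primes of labels of type
$j$, with all $(m+1)r$ primes distinct. Such a point has labels $\pi_{j,l}$. Let
$\omega_W$ be the density of the ideals prime to $W$, and
$\omega=\omega_WL/\varphi_r(0)$. We give the point the mass
\begin{equation}\label{eqn:mu}
\mu=\frac1{|V|}\prod_{j=0}^m\Bigl(\omega\prod_{l=1}^r\varphi(\tau(\pi_{j,l}))/\Lambda_j\Bigr).
\end{equation}

Let $S$ be a set of labels, of which $n\le2$ have type $j$. Let $\fa$ be the
product of their primes, and $\tau_S$ the sum of their $\tau$. Put
\[
\nu_j^S(e)=\omega\sum_{\pp_1\cdots\pp_{r-n}=\nn_j(e)/\fa}\ \prod_l\varphi(\tau(\pp_l))/\Lambda_j,
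\qquad
\ol\nu{}_j^S=\frac{\varphi_{r-n}(\tau_S)}{\varphi_r(0)},
\]
with distinct $\pp_l$. The function $\nu_j^S$ is bounded by a power of $\log Z$.
For the prime of a label, $\pp^2$ divides $\prod_j\nn_j$ with probability
$O(\Nm\pp^{-2})$. So, up to a total mass $o(1)$, the image of $\mu$ on $e$ and a
set $S$ of its labels has the density
\begin{equation}\label{eqn:density}
\prod_{\pi\in S}\psi(\{a,c,G\},\pi)\prod_j\nu_j^S(e)
\end{equation}
with respect to a uniform $e$ and independent random labels with distinct primes.

The next lemma is a linear forms condition in the sense of \cite{GT,CFZ}.

\begin{lemma}\label{lemma:forms}
Let $S$ consist of at most four random labels with distinct primes. Choose
$a,a',c,c'$ uniformly in given cells, each subject to lying in the classes of a
prescribed subset of $S$. Let $\nu_{(1)},\dots,\nu_{(n)}$ be some of the $2m+4$
functions of $G$ obtained by inserting these in the $\nu_j^S$, and let
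$S'\subseteq S$. Whenever $\nu_j^S$ occurs, suppose that $S$ has at most two
labels of type $j$, that these are in $S'$, and that the inserted values lie in
their classes. Then, with $G$ uniform in a cell,
\[
\E\,\Bigl|\,\E_G\Bigl(\prod_{\pi\in S'}\psi(G,\pi)\prod_i\nu_{(i)}\Bigr)-\prod_i\ol\nu_{(i)}\Bigr|=o(1).
\]
\end{lemma}

\begin{proof}
The function $\nu_{(i)}$ depends on a value $N_{(i)}=G_1(p_{(i)},q_{(i)})$. Put
\[
\Delta=\Bigl(M\prod_{\pi\in S}\Nm\pp\prod_ip_{(i)}\prod_{i<i'}(p_{(i)}q_{(i')}-p_{(i')}q_{(i)})\Bigr)^d .
\]
By the assumptions on \eqref{eqn:curve}, the last two products are non-zero
polynomials. The usual bound for the number of solutions of a polynomial
congruence gives
\begin{equation}\label{eqn:divide}
\operatorname{Prob}(\qq\mid\Delta)\ll\Nm\qq^{-\vartheta}+Z^{-\vartheta}
\end{equation}
for ideals $\qq$ of norm $Z^{O(1)}$. Here we use that $\qq$ is prime to $b$ and to
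the $\Nm\pp$ with probability $1-O(Z^{-\vartheta})$. If $\qq$ is prime to $W$, the
constant in front of $\Nm\qq^{-\vartheta}$ does not depend on $w_0$.

A prime that divides both $p_{(i)}$ and $q_{(i)}$, but not $bW$, divides the
values of two fixed non-zero binary forms, one in $(a_1,b)$ and one in $(c_1,b)$.
For primes of norm at most $Z$ this has total probability $O(1/w_0)+o(1)$. Only
$O(1)$ larger primes divide the first value, and each divides the second with
probability $o(1)$. A common factor dividing $b$ also has probability $o(1)$. In
all these cases $\nu_{(i)}=0$, so we may discard them. We also discard the event,
of probability $O(Z^{-\vartheta})$, that $(p_{(i)}:q_{(i)})$ is congruent to the
point $(p_j:q_j)$ given by a label of another type. Then, away from $W$, each
$N_{(i)}$ is equidistributed modulo $\Delta$ in its ideal $\fa$.

We claim that the average of $\nu_{(i)}$ over a class modulo $\Delta$, in a cube
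whose relative size is a negative power of $\log Z$, equals
\begin{equation}\label{eqn:model}
(\ol\nu_{(i)}+O(1/L))\prod_{\pp\mid\Delta,\ \pp\nmid W}
\frac{1_{\pp\,\nmid\,N_{(i)}/\fa}}{1-1/\Nm\pp}
\end{equation}
up to an error whose mean square, over the classes and over $\Delta$, is smaller
than any power of $1/\log Z$.

To see this, divide by a balanced generator of $\fa\fa_0^{-1}$, with $\fa_0$ one
of a fixed set of representatives of the ideal classes. We are left with boundedly
many functions on the lattices $\fa_0$, in a region that we tile by
$(\log Z)^{O(1)}$ cubes. None of this depends on $S$ or $b$. On each cube, the
average over a class is the sum of the Fourier terms with denominator dividing
$\Delta$. If the denominator has norm at most $(\log Z)^{A_1}$, the prime number
theorem for Gr\"ossencharaktere in its Siegel--Walfisz form \cite{Mi,Kai} shows
that the term agrees with the corresponding term of \eqref{eqn:model}, up to any
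power of $1/\log Z$. Since $H$ is large, the large sieve bounds the sum of the
squares of all coefficients with denominator of norm $Z^{O(1)}$ by
$(\log Z)^{O(1)}$. The same bound holds for \eqref{eqn:model}. So by
\eqref{eqn:divide} the other terms contribute $(\log Z)^{O(1)-\vartheta A_1}$ to
the mean square. Taking $A_1$ large proves the claim.

Because $n\le d+1$, interpolation gives integral forms $G^{(i)}$ of degree $d$ and
size $Z^{O(1)}$, divisible by $M\prod\Nm\pp$, with value $\Delta$ at the $i$-th
point and $0$ at the others. We average over the translates of $G_1$ by
$\sum t_iG^{(i)}$, with each $t_i\Delta$ in a cube as in the claim. Outside a
negligible event the $n$ points are at least $(\log Z)^{-O(1)}$ apart, and as far
from $0$. So for small enough cubes this changes $\E_G$ negligibly. The $N_{(i)}$
now vary independently, and we may replace each $\nu_{(i)}$ by
\eqref{eqn:model}.

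Put $\Theta=\sum1/\Nm\pp$, over the primes in \eqref{eqn:model}. The average over
$G$ of the product of all the local factors lies between $1-O(\Theta)$ and
$\exp(O(\Theta))$, up to $o(1)$. By \eqref{eqn:divide},
$\E\exp(O(\Theta))=1+o(1)$.
\end{proof}

We use this lemma only finitely often, so we can now fix $b$.

The \emph{variables} on $\Sigma$ are $a,c,G$, their three cells, and the
$\pi_{j,l}$. A \emph{face} is a set of variables with the following properties.
It does not contain all of $a,c,G$, and it contains the cell of each of its
coordinates. If it contains $c$ and $G$, then it contains all labels of type
$j\ge1$, which we then call its \emph{hidden} labels. Apart from hidden labels it
contains at most one label. The intersection of two faces is a face.

On the values of the variables in a face $\alpha$ we define a measure
$\mm_\alpha$. Take independent uniform coordinates and a random label $\pi$, of
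type $j$ say. Multiply by $\ol\nu{}_j^{\{\pi\}}$ and by $\psi(v,\pi)$ for the
coordinates $v$ in $\alpha$. If there are hidden labels, weight their possible
values by the factors with $j\ge1$ in \eqref{eqn:mu}. The values of positive mass
are the \emph{atoms} of $\alpha$. We also use an atom to denote its inverse image
in $\Sigma$, and write $\mm(o)$ for its mass. For atoms $o$ of $\alpha$ and $o'$
of $\alpha'$ above the same atom $o''$ of $\alpha\cap\alpha'$, put
\begin{equation}\label{eqn:pair}
\mm_{\alpha\alpha'}(o,o')=\kappa\,\mm(o)\,\mm(o')/\mm(o'').
\end{equation}
Here $\kappa=1$, unless $\alpha\setminus\alpha'$ and $\alpha'\setminus\alpha$
contain labels of the same type, in which case
\begin{equation}\label{eqn:kappa}
\kappa=\frac{\varphi_{r-2}(\tau+\tau')\,\varphi_r(0)}{\varphi_{r-1}(\tau)\,\varphi_{r-1}(\tau')}
=\kappa_1+\kappa_2(\tau^2+\tau'^2)+\kappa_3\tau\tau'+O(r^{-2}).
\end{equation}
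The expansion, with $\kappa_i$ depending only on $r$, holds because $\varphi_r$ is
even and $\varphi_r^{(n)}\ll r^{-n/2}\varphi_r(0)$ by Fourier inversion. We take
$r$ so large that $\kappa\le2$.

\begin{proposition}\label{prop:cut}
Let $f$ and $f'$ be functions on the atoms of faces $\alpha$ and $\alpha'$, both
bounded by $1$. Then $\mu(ff')=\mm_{\alpha\alpha'}(ff')+o(1)$.
\end{proposition}

\begin{proof}
We may fix the three cells. Let $S$ consist of the non-hidden label of $\alpha$
and that of $\alpha'$, as far as they exist. We start from \eqref{eqn:density},
and first replace weights $\nu_j^S$ by $\ol\nu{}_j^S$.

If neither face contains both $c$ and $G$, we do so for all $j$. Indeed, $ff'$ is
then a function of $(a,G,S)$ times a function of $(a,c,S)$. We apply the
Cauchy--Schwarz inequality to the difference, doubling $c$, and expand. By
Lemma~\ref{lemma:forms} the terms cancel up to $o(1)$.

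If $\alpha$, say, contains $c$ and $G$, we do so only for $j=0$. Summing $f$ over
the hidden labels outside $S$ gives a function of $(c,G,S)$ bounded by
$\prod_{j\ge1}\nu_j^S$. We absorb $f'$ into it if $\alpha'$ does not contain $a$.
We remove this function by Cauchy--Schwarz, doubling $a$. If $f'$ depends on $a$
and $G$, we remove it too by doubling $c$. Again Lemma~\ref{lemma:forms} applies.

Next we average over the coordinates that lie in neither face, which gives a factor
$1+o(1)$. Let $I$ and $I'$ be the sets of coordinates in $\alpha\setminus\alpha'$
and $\alpha'\setminus\alpha$, let $I''$ be that of $\alpha\cap\alpha'$, and let
$\pi$ and $\pi'$ be the labels of $S$ in these two differences. Our measure now
differs from \eqref{eqn:pair} only by the factors $\psi(I,\pi')$ and
$\psi(I',\pi)$, and by a mass $o(1)$ where the two primes coincide.

Integrate $f$ over $I$ and the hidden labels in $\alpha\setminus\alpha'$, once
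with the factor $\psi(I,\pi')$ and once without. We claim that the results differ
by $o(1)$ in $L^1$. By duality and Cauchy--Schwarz, it suffices to prove that
\[
\int\bigl|\E_{\pi'}\,\epsilon\,\psi(I'',\pi')\,(\psi(I,\pi')-1)\bigr|^2\,\dd\mm_\alpha=o(1)
\]
for any signs $\epsilon$ depending on $\pi$, $\pi'$ and $\alpha\cap\alpha'$.
Expand the square using two copies of $\pi'$. The terms with distinct primes are
$o(1)$ after integration over $I$. Without hidden labels this is the Chinese
remainder theorem. With hidden labels it is Lemma~\ref{lemma:forms}, after
doubling $c$ if $I=\{c\}$. The terms with equal primes contribute
$O(Z^{-\vartheta})$. Indeed, a given prime has probability $O(Z^{-\vartheta})$,
and the average of $\psi(I\cup I'',\pi')$ over the labels with that prime is
$O(1)$, except with probability $O(\Nm\pp^{-2})$, when it is at most $\Nm\pp$.

The same holds for $f'$. At most one of the two integrations involves hidden
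labels. The other gives bounded functions, and by Lemma~\ref{lemma:forms} the
first gives functions that are bounded up to $o(1)$ in $L^1$. So both factors may
be removed.
\end{proof}

The functions that we shall meet have no a priori bound. We can allow this after
removing a small part of $\Sigma$. From now on, norms of functions on atoms are
taken in $L^2(\mm_\alpha)$.

\begin{lemma}\label{lemma:prune}
Let $\eta>0$. If the error in Proposition~\ref{prop:cut} is small enough, there is
a subset $\Sigma'$ of $\Sigma$, invariant under reordering the factorisations,
with $\mu(\Sigma\setminus\Sigma')\le\eta$ and the following properties. Call an
atom \emph{good} if it meets $\Sigma'$.
\begin{enumerate}
\item[(1)] If $o$ is good, then $|\mu(o)-\mm(o)|$ and $\mu(o\setminus\Sigma')$ are
at most $\eta\,\mm(o)$.
\item[(2)] If $f$ and $f'$ are supported on good atoms, then
$|\mu(ff')-\mm_{\alpha\alpha'}(ff')|\le\eta\|f\|\|f'\|$.
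\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta_1$ be small in terms of $\eta$, and let the error be $\eta_2^2$, with
$\eta_2$ small in terms of $\eta_1$. Discard the atoms with
$|\mu(o)-\mm(o)|>\eta_1\mm(o)$. For each pair of faces, discard the atoms $o''$ of
$\alpha\cap\alpha'$ above which the error in Proposition~\ref{prop:cut} can exceed
$\eta_2\mm(o'')$. This removes a mass $O(\eta_2/\eta_1)$.

Consider a remaining $o''$, and normalise $\mm(o'')=1$. Call a set of remaining
atoms above it small if it has $\mm\le\eta_1/16$. As long as there are small sets
$O$ and $O'$, for $\alpha$ and $\alpha'$, with
\[
\mu(O\cap O')>\eta_1(\mm(O)+\mm(O')),
\]
discard them. The total mass $x$ discarded in this way always satisfies
$\eta_1x\le2x^2+\eta_2$, and grows by at most $\eta_1/8$ in each step. So
$x\le2\eta_2/\eta_1$.

We show that (2) holds with error $O(\sqrt{\eta_1})$ on the atoms that are left.
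It suffices to do so above $o''$, for $f$ and $f'$ of norm $1$. Split each into a
part bounded by $4/\sqrt{\eta_1}$ and a part with small support. For a bounded
part of $f$, the difference of the two pairings is represented by a function on
the atoms of $\alpha'$ with supremum $O(\eta_1^{-1/2})$ and $L^1$-norm
$O(\eta_2\eta_1^{-1/2})$. Its $L^2$-norm is therefore negligible. The two parts
with small support contribute $O(\eta_1)$ to $\mm_{\alpha\alpha'}$. Any non-empty
collection of atoms from their supports contains an atom $o$ that meets those of
the other face in mass at most $2\eta_1\mm(o)$. So we can order the atoms in such
a way that each meets the later ones in at most this mass. Grouping the terms of
$\mu(ff')$ by their earlier atom, Cauchy--Schwarz bounds it by
$O(\sqrt{\eta_1})$.

Let $\Sigma_0$ be the union of all discarded atoms and of their images under
reordering. Put $\epsilon_\alpha=\epsilon^{N-|\alpha|}$, with $N$ larger than all
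$|\alpha|$, and $\epsilon$ small in terms of $\eta$ and the number of faces. We
choose $\eta_1$ after $\epsilon$. Starting from $\Sigma_0$, repeatedly add an atom
$o$, of a face $\alpha$, that is not contained in the current set but meets it in
mass more than $\epsilon_\alpha\mu(o)$. Always take $|\alpha|$ minimal. The final
set is the smallest one that contains $\Sigma_0$ and is closed under this rule, so
it is invariant. Its complement $\Sigma'$ satisfies (1) and (2).

Let $x_\alpha$ be the total mass of the added atoms of $\alpha$. We estimate their
intersections with the atoms of $\alpha'$ added before them. These are empty if
$\alpha'\subseteq\alpha$, and have mass at most $x_{\alpha'}$ if
$\alpha'\supsetneq\alpha$. Otherwise, fix an atom $o''$ of $\alpha\cap\alpha'$.
When the last atom of $\alpha$ above $o''$ was added, $o''$ had lost at most a
proportion $\epsilon_{\alpha\cap\alpha'}\le\epsilon\epsilon_\alpha$, by
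minimality. By the previous paragraph but one, these intersections have total mass
$O(\epsilon\epsilon_\alpha x_\alpha+\sqrt{\eta_1}(x_\alpha+x_{\alpha'}))$. Hence
\[
\epsilon_\alpha x_\alpha\ll\mu(\Sigma_0)+\sum_{\alpha'\supsetneq\alpha}x_{\alpha'}
+\sqrt{\eta_1}\sum_{\alpha'}x_{\alpha'} .
\]
Descending induction on $\alpha$ gives $\sum x_\alpha\ll_\epsilon\mu(\Sigma_0)$,
which is as small as we like.
\end{proof}

If $\eta$ is small in terms of the number of cells, then (1) shows that a good
atom stays good when we also prescribe the cells of further coordinates.

\section{Surjectivity of the regulator}\label{sec:main}

We say that a label of type $0$ \emph{belongs} to all three directions, and one of
type $j\ge1$ to directions $2$ and $3$.

\begin{proposition}\label{prop:exists}
For suitable parameters, there is a real function $n$ on the triples that occur in
$\Sigma$ such that $\sum n(e)R(e)\ne0$ and, on every line in direction $i$,
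\begin{enumerate}
\item[(1)] $\sum n(e)\ell_i(e)=0$;
\item[(2)] for each label $\pi$ that belongs to direction $i$, the sum of $n(e)$
over the $e$ having $\pi$ among their labels is $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose $r$ large in terms of $\varepsilon_0$, then small cells, then a small
$\eta$, and finally $w_0$, $L$ and $Z$. In this proof, $o(1)$ is a quantity that
is as small as we like once $r$ is fixed. If there is no such $n$, then linear
algebra gives an identity
\begin{equation}\label{eqn:identity}
R=A_1+A_2+A_3+\Psi_0+\dots+\Psi_m\qquad\text{on }\Sigma'.
\end{equation}
Here $A_i=z_i\cdot\ell_i$, and $\Psi_j=\sum_{i,l}z_{i,j}(\text{line},\pi_{j,l})$,
where $i$ runs through the directions to which type $j$ belongs and the line is
the one through $e$ in direction $i$.

Among all such identities, take one that minimises $\sum\|z_{i,j}\|^2$, and
subject to this $\|z_2\|^2+\|z_3\|^2$. Put $z_1=0$ on the lines that are not good.
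Then all coefficients are supported on good atoms. Minimality has four
consequences, in which all averages refer to the measures $\mm$.
\begin{enumerate}
\item[(a)] On each line, $z_{i,j}$ is orthogonal to $1$ and to $\tau(\pi)$.
Indeed, $\sum_l\tau(\pi_{j,l})$ is an affine function of
$\sum_\iota\log|N_j|_\iota$, so both can be absorbed in $A_i$.
\item[(b)] For a single label and $i\ne i'$, the pairing \eqref{eqn:pair} of
$z_{i,j}$ and $z_{i',j}$ is non-negative. Indeed, a function of the label and the
common coordinate can be moved from one to the other, so they have the same
integral above each atom of the common face.
\item[(c)] If $j\ge1$, then $z_{i,j}$ has mean $0$ in $a$. Indeed, a part that is
independent of $a$ contributes a function of $(c,G)$, which can be absorbed in
$A_1$.
\item[(d)] $(z_2,z_3)$ is orthogonal to the projection of $\ker T_V$.
\end{enumerate}

Let $\NN^2=1+\sum\|z_i\|^2+\sum\|z_{i,j}\|^2$. We replace $R$ and the $\ell_i$ by
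their values at the centres of the cells. Then every term in
\eqref{eqn:identity} is a function on the good atoms of a face. By
Lemma~\ref{lemma:prune}(1), the two sides differ by $o(1)\NN$ in $L^2(\Sigma,\mu)$.
By Lemma~\ref{lemma:prune}(2), we can compute inner products of terms using
\eqref{eqn:pair}, with errors $o(1)\NN^2$.

By (a), a term with a label pairs to zero with the terms that have no label, and
with those that have a label of another type, provided that its label is not
hidden in the other face. By (a) and \eqref{eqn:kappa}, two terms with different
labels of type $j$ pair to $O(r^{-2})\sum_i\|z_{i,j}\|^2$. Labels of type $0$ are
never hidden. So pairing \eqref{eqn:identity} with $\Psi_0$, and using (b), gives
\[
(r-O(1))\sum_i\|z_{i,0}\|^2\le o(1)\NN^2 .
\]
Therefore
\[
E=R-A_1-A_2-A_3-\Psi_1-\dots-\Psi_m
\]
has norm $o(1)\NN$.

Now view each term of $E$ as a function with values in $L^2(V_1)$, on a face that
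contains neither $a$ nor its cell. Labels of type $j\ge1$ impose no condition on
$a$, so this does not change the pairings \eqref{eqn:pair}.
Lemma~\ref{lemma:prune}(2) holds for such functions, by applying it for each $a$.
Hence the norm $\|E\|_*$ in $L^2(\mu;L^2(V_1))$ is also $o(1)\NN$.

Let $\Pi$ be the projection of $L^2(V_1)$ onto the orthogonal complement of the
entries of $\ell_1$. It depends only on the cells of $c$ and $G$, and
$\Pi A_1=0$. We expand $\|\Pi E\|_*^2$ as before; no hidden labels are left. The
terms without a label give the square of the norm of $\Pi(R-A_2-A_3)$ on the whole
grid $V$. By Proposition~\ref{prop:closed}(1), (2) and by (d), this is at least
\[
\varepsilon_0(1+\|z_2\|^2+\|z_3\|^2)-o(1)\NN^2 .
\]

For a single label $\pi$ of type $j$, put
$F(c,G)=z_{3,j}(\cdot,c,\pi)+z_{2,j}(\cdot,G,\pi)$. Given $\pi$, the coordinates
$c$ and $G$ are independent under \eqref{eqn:pair}, and equidistributed among the
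cubes up to $o(1)$. The alternating sum of $F$ over the four pairs formed from
$c,c'$ and $G,G'$ is zero. By (c), the functions $F-\Pi F$ have mean $0$. So
Proposition~\ref{prop:closed}(3) bounds $\|F(c,G)\|$ in terms of the four
$\|\Pi F\|$ whenever the cubes are different. Averaging over $c'$ and $G'$, and
using (b), we find that the terms with this label contribute at least
$\varepsilon_1\sum_i\|z_{i,j}\|^2-o(1)\NN^2$, where $\varepsilon_1>0$ depends only
on $\varepsilon_0$. There are $r$ labels of each type, so altogether
\[
\varepsilon_0(1+\|z_2\|^2+\|z_3\|^2)+(\varepsilon_1r-O(1))\sum_{j\ge1}\sum_i\|z_{i,j}\|^2\le o(1)\NN^2 .
\]
The $O(1)$ does not depend on $r$. So for large $r$, every summand of $\NN^2$
other than $\|z_1\|^2$ is $o(1)\NN^2$. Then $\|A_1\|_*=o(1)\NN$ as well, and
Proposition~\ref{prop:closed}(2) gives $\|z_1\|=o(1)\NN$. This contradicts
$\NN\ge1$.
\end{proof}

We can now state the main result.

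\begin{theorem}\label{thm:main}
Let $C$ be a smooth, projective, geometrically irreducible curve of genus $g$ over
a number field $k$. Suppose that over $\ol k$ it has an equation
\eqref{eqn:curve}, or more generally that its Jacobian is an isogeny factor of a
product of Jacobians of such curves. Then Beilinson's regulator on $K_4^{(3)}(C)$
is surjective. In particular, $\dim_\Q K_4^{(3)}(C)\ge g[k:\Q]$.
\end{theorem}

Together with Proposition~\ref{prop:which} this gives the following.

\begin{corollary}\label{cor:main}
Over every number field, the regulator on $K_4^{(3)}$ is surjective for all curves
of geometric gonality at most $5$, for all curves of genus at most $8$, and for
all curves in Proposition~\ref{prop:which}(2).
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The regulator is compatible with correspondences, and with the transfer from a
finite extension of $k$. So we may assume that $C$ is given by \eqref{eqn:curve}
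over $k$, and that $k$ is as in Sections~\ref{sec:construction}
and~\ref{sec:periods}. The target of the regulator is then
$\bigoplus_\iota H^1(C_\iota,\R)$. It suffices to find, for each $\gamma\ne0$, an
element whose regulator has a non-zero period on $\gamma$. Let $n$ be as in
Proposition~\ref{prop:exists}.

We claim that $n$ satisfies the conditions of Proposition~\ref{prop:cocycle} after
tensoring with $\R$. Condition (i) is part of Proposition~\ref{prop:exists}(1). By
Dirichlet's unit theorem, it is enough to check (ii) and (iii) after applying each
valuation and each $\log|\cdot|$. For the logarithms this is again
Proposition~\ref{prop:exists}(1). The valuation of $N_j$ at $\pp$ is a constant,
plus $1$ if $e$ has a label of type $j$ with prime $\pp$. So (ii) follows from
Proposition~\ref{prop:exists}(2).

For (iii), fix a prime of $\ol k$ above $\pp$. On the line, $G_1(p_j,q_j)$ is an
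integral polynomial in $a_1$ or $c_1$. By Gauss's lemma it is an integral constant
times a product of primitive linear factors, and these are constant multiples of
the $z-\theta$. The valuation of each factor is at most that of $G_1(p_j,q_j)$. If
$\pp$ divides $W$, it is therefore constant on the line, by the congruence modulo
$M$. If not, it is $0$ unless $e$ has a label of type $j$ with prime $\pp$. In
that case it is at most the valuation of $\pp$, so it is determined by the label.
Hence (iii) also follows from Proposition~\ref{prop:exists}(2), which proves the
claim.

Let $\mathcal Z$ be the space of $\Q$-valued functions on the support of $n$ that
satisfy (i)--(iii). These conditions are $\Q$-linear, so $n$ is in
$\mathcal Z\otimes\R$. The elements of $\mathcal Z$ give Galois invariant cocycles
over a finite Galois extension $k'$ of $k$, over which we may assume all zeroes
and poles to be rational. Each point $P$ in the definition of $\ell_2$ and
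$\ell_3$ is constant in direction $2$ or in direction $3$. So by
Proposition~\ref{prop:exists}(1), $D$ vanishes on the residues of
$\sum n(e)\xi_e$ at all embeddings of $k'$. By (II), $n$ is a real combination of
elements of $\mathcal Z$ that give unramified cocycles.

Since $\sum n(e)R(e)\ne0$, Lemma~\ref{lemma:period} shows that one of these
cocycles $\Xi$ has $\int_\gamma\rho(\Xi)\ne0$. By (I), the class of $\rho(\Xi)$ is
a non-zero multiple of the regulator of an element of $K_4^{(3)}(C_{k'})$. This
class is the same at all embeddings of $k'$ above a given $\iota$. So the transfer
of that element to $k$ has a non-zero period on $\gamma$, as required.
\end{proof}

\end{document}
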